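\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\bA}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{atheorem}{Theorem}
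\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{remark}[theorem]{Remark}

\title{On the cohomology of $\SL_n(\Z)$ in codimension at most $n+8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The group $\SL_n(\Z)$ has virtual cohomological dimension $\binom n2$. Br\"uck--Miller--Patzt--Sroka--Wilson proved that $H^{\binom n2-i}(\SL_n(\Z);\Q)$ vanishes for $i=2$ and $n\geq 3$, and Deng proved that it vanishes for all $i\leq n-2$. We compute this group for all $n$ and all $i\leq n+8$. This determines the first nonzero groups and gives new vanishing theorems: for $n\geq 21$, the group is zero when $i-n$ is $1$, $2$, $3$, $6$ or $7$. For even $n$, we also show that $H^{\binom n2-i}(\GL_n(\Z);\Q)$ vanishes for $i<(10n-13)/7$. Classes built from Ramanujan's cusp form show that this range is sharp for infinitely many $n$.
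\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Steinberg homology and the Church--Farb--Putman conjecture}

This paper concerns the rational cohomology of $\SL_n(\Z)$ and $\GL_n(\Z)$ in high degrees. Let $\St_n$ denote the top reduced rational homology of the Tits building of $\Q^n$. Borel--Serre duality \cite{BS} gives
\[
H^{\binom n2-i}(\SL_n(\Z);\Q)\cong H_i(\SL_n(\Z);\St_n),
\]
and the number $i$ is called the \emph{codimension}. The action of $\GL_n(\Z)/\SL_n(\Z)$ splits this group into two eigenspaces. Their dimensions are
\begin{equation}\label{eq_b}
b_\eps(n,i):=\dim H_i(\GL_n(\Z);\St_n\otimes{\det}^{\eps})=\dim H^{\binom n2-i}(\GL_n(\Z);{\det}^{n-1+\eps}),\qquad \eps\in\{0,1\};
\end{equation}
see Putman--Studenmund \cite{PS} for the twist.

Church--Farb--Putman \cite{CFP} conjectured that these numbers are zero for $i\leq n-2$. The case $i=0$ is due to Lee--Szczarba \cite{LS}, the case $i=1$ to Church--Putman \cite{CP}, and the case $i=2$ to Br\"uck--Miller--Patzt--Sroka--Wilson \cite[Theorem B]{BMPSW}. Deng \cite{Deng} recently proved the whole conjecture using automorphic forms.

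For $i\geq n-1$, many nonzero classes are known. Franke \cite{Fr08} computed the summand of the cohomology that has the Hecke eigenvalues of the constant function. Classes were constructed by other methods by Ash--Miller--Patzt \cite{AMP}, Brown--Chan--Galatius--Payne \cite{BCGP}, Brown--Hu--Panzer \cite{BHP}, Brown--Panzer--Portner \cite{BPP} and Patzt--Willwacher \cite{PW}. For general $n$, these results bound $b_\eps(n,i)$ from below. We determine it exactly in the ten codimensions that follow the Church--Farb--Putman range.

\subsection{A formula for the Betti numbers}

For $k\geq1$, let $\lambda_k=\prod_{j=1}^{k-1}(1+t^{4j+1})$. Define power series
\[
A_0=\frac{1+x}{1-\sum_{k\geq1}x^{2k+1}t^{2k+1}\lambda_k},\qquad
A_1=\frac{1+x^2t}{1-\sum_{k\geq1}x^{2k+2}t^{4k+2}\lambda_k}.
\]
Their coefficients of $x^{10}$ are
\[
a_0=t^9(1+\lambda_4)+t^{10}(\lambda_2^2+2\lambda_3),\qquad
a_1=t^{13}+t^{15}\lambda_3+2t^{16}\lambda_2+t^{18}\lambda_4.
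\]
Finally, let
\[
\Phi_\eps=\frac{A_\eps}{1-x^{12}\,t^{10}\,a_{1-\eps}\,A_\eps}.
\]

\begin{atheorem}\label{ThmA}
For all $n\geq1$, $i\geq 0$ and $\eps\in\{0,1\}$, the number $b_\eps(n,i)$ is at least the coefficient of $x^nt^i$ in $\Phi_\eps$. Equality holds if $i\leq n+8$, and it holds for all $i$ if $n\leq12$.
\end{atheorem}

The series $A_\eps$ describes Franke's summand, and the denominator of $\Phi_\eps$ comes from the cusp form $\Delta$ of weight $12$. The main content of Theorem~\ref{ThmA} is the upper bound for arbitrary $n$. For $n\leq 11$, the theorem can be deduced from \cite{Fr08} and the work of Chenevier--Lannes \cite{CL}; compare Grbac--Grobner \cite{GG}. The case $i\leq n-2$ is Deng's theorem, which our proof does not use.

\subsection{Applications to the cohomology of $\SL_n(\Z)$}

Let $d_n$ be the number of ways to write $n$ as an ordered sum of odd integers that are at least $3$. Thus $\sum_n d_nx^n=(1-x^2)/(1-x^2-x^3)$.

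\begin{atheorem}\label{ThmB}
Let $n\geq3$. The group $H^{\binom n2-i}(\SL_n(\Z);\Q)$
\begin{enumerate}
\item vanishes for $i\leq n-2$, has dimension $d_{n-1}$ for $i=n-1$, and has dimension $d_n$ for $i=n$;
\item vanishes for $i\in\{n+1,n+2,n+3\}$ if $n\geq11$ or $n$ is odd;
\item vanishes for $i\in\{n+6,n+7\}$ if $n\geq21$ or $n$ is odd.
\end{enumerate}
\end{atheorem}

In particular, the lower bounds of \cite[Theorem 1]{BPP} and \cite[Theorem 2]{PW} account for all of the cohomology in codimensions $n-1$ and $n$.

\subsection{Applications to the cohomology of $\GL_n(\Z)$}

For odd $n$, the groups $\GL_n(\Z)$ and $\SL_n(\Z)$ have the same rational cohomology. For even $n$, we raise the slope of the vanishing range from $1$ to its optimal value.

\begin{atheorem}\label{ThmC}
Let $n\geq 2$ be even. Then
\[
H^{\binom n2-i}(\GL_n(\Z);\Q)\cong0\qquad\text{for } i<\frac{10n-13}{7}.
\]
If $n=14j+2$ and $i=(10n-13)/7=20j+1$, this group has dimension $2^j$.
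\end{atheorem}

\subsection{Proof structure and paper outline}

By Franke \cite{Fr98} and Franke--Schwermer \cite{FS}, the cohomology is a direct sum over cuspidal supports. In Section~\ref{SecDef}, we describe the dual of each summand using a module $\Lambda_\phi$ over a power series ring. In Section~\ref{SecFilt}, we filter $\Lambda_\phi$ by pole orders. This is a coarsened dual form of Franke's filtration. Its new feature is that each string of consecutive characters in the support stays in a single Levi factor, however many cusp forms are centred inside that string. The cancellations in the cohomology of such a string are therefore kept. We compute them in Section~\ref{SecCoh}, where we rederive Franke's complex of compact duals \cite{Fr08} in the relative form that we need. Section~\ref{SecCluster} contains the degree estimate, and Section~\ref{SecMain} the proofs of the main theorems.

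Several ideas come from earlier work. Grbac--Grobner \cite{GG} used the classification of \cite{CL} to restrict the supports. Splitting a support into components, counting the entries of its infinitesimal character with weights, and cutting between consecutive factors all occur in \cite{Deng}, where the cuts handle components with at most two cuspidal factors of higher rank. All our results are rational, and we say nothing about torsion.

\section{Definitions}\label{SecDef}

In this section, we define the modules $\Lambda_\phi$, list the results on automorphic forms that we use, and state our main technical theorem.

\subsection{Blocks and supports}

An \emph{interval} is a finite set of consecutive elements of $\Z$ or of $\Z+\frac12$. For a finite nonempty set $S\subset\R$, its \emph{centre} $x_S$ is its mean and its \emph{hull} is $[\min S,\max S]\subset \R$.

\begin{definition}
A \emph{block} is a finite nonempty subset $B$ of $\Z$ or $\Z+\frac12$, of size $m_B$, together with a cuspidal automorphic representation $\pi_B$ of $\PGL_{m_B}(\bA_\Q)$ that is unramified at every prime and has infinitesimal character $B-x_B$. Its \emph{width} is $w_B=\max B-\min B$. If $m_B=1$, then $\pi_B$ is trivial and we call $B$ a \emph{point}. Otherwise we call $B$ \emph{large}.
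\end{definition}

By Clozel's purity lemma \cite[Lemme 4.9]{Clozel}, a block is symmetric about its centre and $\pi_{B,\infty}$ is tempered. More precisely, $\pi_{B,\infty}$ is induced from one discrete series $D_w$ of $\GL_2(\R)$ for each pair $x_B\pm w/2$ in $B$, and from one further character if $m_B$ is odd.

\begin{theorem}[{Chenevier--Lannes \cite[Theorem F]{CL}}]\label{ThmCL}
If $B$ is large and $w_B\leq22$, then $\pi_B$ is one of
\[
\Delta_{11},\ \Delta_{15},\ \Delta_{17},\ \Delta_{19},\ \Delta_{21},\quad \Sym^2\Delta_{11},\quad \Delta_{19,7},\ \Delta_{21,5},\ \Delta_{21,9},\ \Delta_{21,13}.
\]
Here $\Delta_w$ has size $2$ and width $w$ and is generated by the cusp form of weight $w+1$, the representation $\Sym^2\Delta_{11}$ has size $3$ and width $22$, and $\Delta_{w,v}$ has infinitesimal character $\{\pm w/2,\pm v/2\}$.
\end{theorem}

All $L$-functions below are completed. The forms $\Delta$ and $\Delta E_4$ are positive on the imaginary axis, so their Mellin transforms give
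\begin{equation}\label{eq_central}
L(\tfrac12,\Delta_{11})\neq0\quad\text{and}\quad L(\tfrac12,\Delta_{15})\neq0.
\end{equation}

\begin{definition}
A \emph{support} $\phi$ is a finite set of pairwise disjoint blocks in a common coset of $\Z$. We write $S(\phi)$ for their union, and call its size and centre the \emph{rank} and \emph{centre} of $\phi$. A support is \emph{standard} if $S(\phi)$ is an interval with centre $0$.

Two blocks $B$ and $B+1$ of $\phi$ with $\pi_B=\pi_{B+1}$ are joined by an \emph{edge}. Let $E=E(\phi)$ be the set of edges. For $J\subseteq E$, the components of the graph $(\phi,J)$ are the \emph{$J$-segments}. A \emph{run} is an $E$-segment that consists of points.
\end{definition}

\subsection{Definition of $\Lambda_\phi$}

\begin{convention}
A \emph{module} of rank $n$ is a $(\mathfrak{gl}_n,K)$-module, where $K=\OO(n)$. We write $H^*(X)$ for $H^*(\mathfrak{gl}_n,K;X)$ and $\sgn$ for the sign of the determinant. Duals and completed tensor products are formed one $K$-type at a time. We write $X_1\times\dots\times X_k$ for the normalised induction of the completed tensor product of the $X_j$ from the block upper triangular parabolic. This operation is exact in each variable.
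\end{convention}

Fix a support $\phi$ and let $\cO=\CC[[z_B:B\in\phi]]$. For an edge $e=\{B,B+1\}$, put $u_e=z_{B+1}-z_B$, and let $u_J=\prod_{e\in J}u_e$. By \emph{modulo $J$} we mean modulo the ideal $(u_e:e\in J)$.

For an ordering $\sigma=(B_1,\dots,B_r)$ of $\phi$, let $I_\sigma$ be the space of $K$-finite, $\GL_n(\widehat\Z)$-invariant vectors in
\[
\pi_{B_1}|{\det}|^{x_{B_1}+z_{B_1}}\times\dots\times\pi_{B_r}|{\det}|^{x_{B_r}+z_{B_r}}.
\]
In the compact picture, $I_\sigma$ is independent of $z$ and the Lie algebra acts polynomially in $z$. Hence $\cI_\sigma=I_\sigma\otimes\cO$ is a module.

Let $M(\sigma',\sigma)$ be the standard global intertwining operator and let $N(\sigma',\sigma)$ be the normalised intertwining operator at the real place. Once the elements $z_B-z_{B'}$ are inverted, both are isomorphisms from $\cI_\sigma$ to $\cI_{\sigma'}$. Both families are transitive in the orderings and compatible with induction in stages. We use the following standard properties. In (I1)--(I3), the ordering $\sigma'$ arises from $\sigma=(\dots,B,B',\dots)$ by swapping $B$ and $B'$, and $x_B\geq x_{B'}$.

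\begin{itemize}
\item[(I1)] The operator $N(\sigma',\sigma)$ is holomorphic and nonzero at $z=0$, as the inducing representations are tempered \cite[Section I.1]{MW89}.
\item[(I2)] Up to a unit of $\cO$, we have $M(\sigma',\sigma)=(z_B-z_{B'})^{\nu(B,B')}N(\sigma',\sigma)$, where $\nu(B,B')$ is the order of $L(s,\pi_B\times\pi_{B'}^\vee)/L(s+1,\pi_B\times\pi_{B'}^\vee)$ at $s=x_B-x_{B'}$. These $L$-functions have no zeros outside $0<\operatorname{Re}s<1$. They are entire, except for simple poles at $0$ and $1$ if $\pi_B=\pi_{B'}$; see \cite{Shahidi} and \cite[Appendice]{MW89}. So $\nu=-1$ if $\{B,B'\}$ is an edge, $\nu\geq0$ if $x_B-x_{B'}=\frac12$, and $\nu=0$ otherwise.
\item[(I3)] Suppose that one of $B,B'$ is a point $c$ and the other has equally many elements on both sides of $c$. Then $N(\sigma',\sigma)$ is an isomorphism $\cI_\sigma\to\cI_{\sigma'}$. Indeed, it is a product of operators induced from those for twists of $D_w\times|\cdot|^s$ with $|s|<w/2$. These representations of $\GL_3(\R)$ are irreducible by Speh's criterion (see \cite{Moeglin}), so each factor is invertible at $z=0$ by (I1).
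\item[(I4)] Let $\Sigma$ be a segment, with decreasing ordering $\sigma$ and increasing ordering $\sigma^\circ$. At $z=0$, the image of $N(\sigma^\circ,\sigma)$ is the unique irreducible quotient $U_\Sigma$ of $I_\sigma$ \cite[Chapter IV]{BW}. Its image modulo $E(\Sigma)$ is therefore $U_\Sigma[[z]]$, the twist of $U_\Sigma\otimes\CC[[z]]$ by $|{\det}|^z$.
\end{itemize}

To \emph{sort} a collection of disjoint sets means to order them by increasing centre, with ties broken by increasing minimum.

\begin{definition}
Let $\alpha$ be the sorted ordering of $\phi$. Define
\[
\cL_\sigma=N(\alpha,\sigma)\cI_\sigma,\qquad \Lambda_\sigma=M(\alpha,\sigma)\cI_\sigma,\qquad \Lambda_\phi=\sum_\sigma\Lambda_\sigma.
\]
If $\phi$ is standard, let $H^*(\phi,\eps)=H^*(\Lambda_\phi\otimes\sgn^\eps)$. If $S(\phi)$ is any interval, define $H^*(\phi,\eps)$ by translating $\phi$ to a standard support. In rank $n$, the \emph{excess} of a class of degree $q$ is $q-2n$.
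\end{definition}

\subsection{Automorphic forms and duality}

Let $\cD$ be the space of distributions supported at $z=0$, whose dual is $\cO$. Form $I_\sigma^\vee$ from the representations $\pi_B^\vee|{\det}|^{-x_B-z_B}$. Then $\cI_\sigma^\vee=I_\sigma^\vee\otimes\cD$ is a module with dual $\cI_\sigma$. Choose a nonzero polynomial $\theta(z)$ that clears the poles near $z=0$ of the operators $M$ and of the Eisenstein series $\Eis(v,z)$ for $v\in I^\vee_\alpha$. Let $\cA_\phi$ be the image of $\cI_\alpha^\vee$ under $v\otimes D\mapsto D(\theta\Eis(v,\cdot))$. We need three global results.

\begin{itemize}
\item[(G1)] The space $\cA_\phi$ consists of all automorphic forms of level one with cuspidal support dual to $\phi$ \cite[Theorem 1.4]{FS}. Together with \cite[Theorem 18]{Fr98}, this gives
\[
H^*(\GL_n(\Z);{\det}^\eps\otimes\CC)\cong\bigoplus_\phi H^*(\cA_\phi\otimes\sgn^\eps),
\]
where $\phi$ runs over the standard supports of rank $n$. (These references divide by the centre $\R_{>0}$. We instead allow polynomials in $\log|{\det}|$, which gives the same cohomology.)
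\item[(G2)] Let $f$ be an automorphic form on $\R_{>0}\GL_n(\Q)\backslash\GL_n(\bA)$. Suppose that the real part of each of its cuspidal exponents is a nonpositive combination of simple roots. Then $f$ is a finite sum of derivatives, at purely imaginary parameters, of Eisenstein series induced from the discrete spectra of Levi subgroups, $\GL_n$ included. This is the smallest step of the filtration in \cite[Theorem 14]{Fr98}.
\item[(G3)] The representations in the discrete spectrum of $\GL_n$ correspond bijectively, via their cuspidal supports, to the sets $\{\pi|{\det}|^{j-(d+1)/2}:1\leq j\leq d\}$ with $\pi$ unitary cuspidal on $\GL_{n/d}$. Each occurs once, and its cuspidal constant term has increasing exponents \cite{MW89}.
\end{itemize}

By \cite[II.1.7 and II.1.8]{MW95}, the cuspidal constant terms of the form attached to $v\otimes D$ consist of one term for each ordering $\sigma$, namely $\theta M(\alpha,\sigma)^{\mathrm t}(v\otimes D)\in\cI_\sigma^\vee$. Distinct orderings with the same parabolic give distinct infinitesimal characters of its Levi subgroup. Hence each term depends only on the automorphic form, and we obtain maps
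\[
c_\sigma\colon\cA_\phi\longrightarrow\cI_\sigma^\vee.
\]

\begin{proposition}\label{PropDual}
The dual of $\cA_\phi$ is isomorphic to $\Lambda_\phi$, in such a way that the transpose of $c_\sigma$ is $M(\alpha,\sigma)$. Moreover,
\[
b_\eps(n,i)=\sum_\phi\dim H^{n+i}(\phi,\eps),
\]
where $\phi$ runs over the standard supports of rank $n$. In particular, codimension $i$ corresponds to excess $i-n$.
\end{proposition}

\begin{proof}
An automorphic form with vanishing cuspidal components is zero \cite[I.3.7]{MW95}. So $\cA_\phi$ is isomorphic to the image of $(\theta M(\alpha,\sigma)^{\mathrm t})_\sigma\colon\cI_\alpha^\vee\to\bigoplus_\sigma\cI_\sigma^\vee$. The dual of the image of a linear map is the image of its transpose, which here is $\theta\Lambda_\phi\cong\Lambda_\phi$.

The space of symmetric matrices has dimension $\binom n2+n$, and $K$ acts on its top exterior power by $\sgn^{n-1}$. Thus the wedge product identifies the dual of $H^{\binom n2-i}(\cA_\phi\otimes\sgn^{n-1+\eps})$ with $H^{n+i}(\Lambda_\phi\otimes\sgn^\eps)$. Now apply \eqref{eq_b} and (G1).
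\end{proof}

\subsection{Clusters}

\begin{definition}
A \emph{cluster} is a support $\phi$ such that $S(\phi)$ is an interval whose hull is the union of the hulls of the large blocks of $\phi$.
\end{definition}

The next three sections prove the following theorem, from which our main results follow quickly.

\begin{theorem}\label{ThmCluster}
Let $\phi$ be a cluster of rank $n$ and let $\eps\in\{0,1\}$.
\begin{enumerate}
\item We have $n\geq12$, and every nonzero class in $H^*(\phi,\eps)$ has excess at least $n/2+1$.
\item Up to translation, there is exactly one cluster of rank $12$. It satisfies $\sum_i\dim H^{12+i}(\phi,\eps)\,t^i=t^{10}a_{1-\eps}$.
\item If $n>12$, every nonzero class in $H^*(\phi,\eps)$ has excess at least $11$.
\end{enumerate}
\end{theorem}

\section{Constructing the filtration}\label{SecFilt}

Fix a support $\phi$. For $J\subseteq E$, let $\sigma_J$ be the ordering obtained by sorting the $J$-segments and listing each of them in decreasing order. An edge appears in decreasing order in $\sigma_J$ exactly if it lies in $J$. By (I1) and (I2), we have $\cL_\sigma\subseteq\cI_\alpha$ and $u_E\Lambda_\phi\subseteq\cI_\alpha$, and
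\begin{equation}\label{eq_mu}
u_E\Lambda_{\sigma_J}=u_{E\setminus J}\,\mu_J\,\cL_{\sigma_J},\qquad \mu_J=\prod(z_B-z_{B'})^{\nu(B,B')}.
\end{equation}
The product runs over the pairs with $x_B-x_{B'}=\frac12$ for which $B$ precedes $B'$ in $\sigma_J$. Such blocks lie in different $E$-segments, so $\mu_J$ is nonzero modulo $E$. For $f\in\Lambda_\phi$, let $\Res_Jf$ be the reduction of $u_Ef$ modulo $J$.

\begin{definition}
An edge between points $c$ and $c+1$ is \emph{special} if $\phi$ has a block $B$ with $x_B=c+\frac12$ and $L(\frac12,\pi_B)=0$. Let $E'\subseteq E$ consist of the special edges and the edges between large blocks.
\end{definition}

\begin{definition}
Let $R$ be a run, viewed as a support in its own right. For disjoint subsets $G,C\subseteq E(R)$, whose elements we call \emph{glued} and \emph{cut}, define
\[
X(R;G,C)=\sum_{G\subseteq J\subseteq E(R)\setminus C}\Res_G\Lambda_{\sigma_J}.
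\]
\end{definition}

The goal of this section is the following result.

\begin{theorem}\label{ThmFilt}
We have $\Lambda_\phi=\sum_J\Lambda_{\sigma_J}$. This module has a finite filtration whose associated graded is a direct sum of modules $\Gamma_G$, one for each $G\subseteq E'$, of the following form. Let $\psi_1,\dots,\psi_k$ be the sorted list of the runs of $\phi$ and the $G$-segments of large blocks. Then
\[
\Gamma_G\cong X_1\times\dots\times X_k,
\]
where $X_j=U_{\psi_j}[[z]]$ if $\psi_j$ consists of large blocks, and $X_j=X\bigl(R;\,G\cap E(R),\,(E'\setminus G)\cap E(R)\bigr)$ if $\psi_j=R$ is a run.
\end{theorem}

\subsection{Residues}

Let $Q_J$ be the product, under $\times$, of the modules $U_\Sigma[[z]]$ for the sorted $J$-segments $\Sigma$. By (I4), there is a surjection $\Lambda_{\sigma_J}\cong\cI_{\sigma_J}\to Q_J$. Let $Y_J$ be its kernel.

\begin{lemma}\label{LemRes}
Let $J\subseteq E$.
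\begin{enumerate}
\item If every $J$-segment appears in increasing order in $\sigma$, then $N(\alpha,\sigma)$ is injective modulo $J$.
\item The kernel of $\Res_J$ on $\Lambda_{\sigma_J}$ is $Y_J$. If $J'\not\subseteq J$, then $\Res_{J'}$ vanishes on $\Lambda_{\sigma_J}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A reduced word expresses $N(\alpha,\sigma)$ as a product of operators as in (I1), each swapping blocks $B,B'$ from different $J$-segments. On every $K$-type, the determinant of such a factor is a nonzero power series in $z_B-z_{B'}$. It stays nonzero modulo $J$. This proves (1).

Let $\sigma_J^\circ$ arise from $\sigma_J$ by reversing each $J$-segment, so that $N(\alpha,\sigma_J)=N(\alpha,\sigma_J^\circ)N(\sigma_J^\circ,\sigma_J)$. Modulo $J$, the right factor is the map onto $Q_J$ followed by an inclusion, and the left factor is injective. The scalar $u_{E\setminus J}\mu_J$ in \eqref{eq_mu} is nonzero modulo $J$, and it is zero modulo $J'$ if $J'\not\subseteq J$. This proves (2).
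\end{proof}

\subsection{Generators of $\Lambda_\phi$}

Call an ordering of $\phi$ \emph{unstable} if some nonempty initial part of it has smaller centre than $\phi$. Let $\Lambda^{\mathrm u}_\phi$ be the sum of the $\Lambda_\sigma$ with $\sigma$ unstable.

\begin{lemma}\label{LemSS}
If all $E$-segments of $\phi$ have the same centre, then $\Lambda_\phi=\Lambda_\phi^{\mathrm u}+\Lambda_{\sigma_E}$ and $Y_E\subseteq\Lambda_\phi^{\mathrm u}$. Otherwise, $\Lambda_\phi=\Lambda_\phi^{\mathrm u}$.
\end{lemma}

\begin{proof}
Let $\cA'\subseteq\cA_\phi$ be the common kernel of the $c_\sigma$ with $\sigma$ unstable. By Proposition~\ref{PropDual}, its dual is $\Lambda_\phi/\Lambda_\phi^{\mathrm u}$. Let $y$ be the centre of $\phi$ and let $f\in\cA'$. Then $|{\det}|^yf$ is a polynomial in $\log|{\det}|$ whose coefficients satisfy the hypothesis of (G2). We apply (G2) and keep only the terms with the cuspidal support of $f$. By (G3), each of them comes from a decomposition of $\phi$ into segments of centre $y$. Disjoint segments inside one $E$-segment have different centres, so this must be the decomposition into $E$-segments. Hence $\cA'=0$ unless all $E$-segments have centre $y$.

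Assume that they do. Intertwining operators between discrete data are holomorphic and invertible on the imaginary axis. By the functional equation, we may therefore take the segments in sorted order in every term. So $f$ is the Eisenstein series of an element $v$ of the module induced from the discrete representations, with derivatives in one variable for each segment. The constant terms of the discrete representations embed this module in $\cI^\vee_{\sigma_E}$. By (G3) and (I4), its image is the annihilator of the kernel of $\cI_{\sigma_E}\to Q_E$.

In the constant term formula for this Eisenstein series, only the identity element of the Weyl group produces the ordering $\sigma_E$, since the blocks are distinct. Hence $c_{\sigma_E}(f)=v$. It follows that $c_{\sigma_E}$ is injective on $\cA'$ and that its image annihilates $Y_E$. Dualising gives the two claims.
\end{proof}

For each $J$, choose a linear complement $Z_J$ of $Y_J$ in $\Lambda_{\sigma_J}$.

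\begin{lemma}\label{LemSpan}
We have $\Lambda_\phi=\bigoplus_{J\subseteq E}Z_J$ and $\Lambda_{\sigma_J}\subseteq\bigoplus_{J'\subseteq J}Z_{J'}$.
\end{lemma}

\begin{proof}
We use Harder--Narasimhan polygons. For $\sigma=(B_1,\dots,B_r)$, consider the piecewise linear function on $[0,n]$ that starts at $0$ and has slope $x_{B_j}$ on consecutive intervals of length $m_{B_j}$. Let $p_\sigma$ be its greatest convex minorant and let $\hgt(\sigma)=\int_0^np_\sigma$. Write $\Lambda_{<\sigma}$ for the sum of all $\Lambda_{\sigma'}$ with $\hgt(\sigma')<\hgt(\sigma)$.

The corners of $p_\sigma$ cut $\sigma$ into orderings of supports $\phi_1,\dots,\phi_l$ with strictly increasing centres. Let $\sigma'$ be any concatenation of orderings of $\phi_1,\dots,\phi_l$. Its polygon passes through the same corners. Hence $\hgt(\sigma')\leq\hgt(\sigma)$, with strict inequality exactly if one of the $l$ orderings is unstable.

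We now apply Lemma~\ref{LemSS} to each $\phi_j$ and induce in stages. If some $\phi_j$ has $E(\phi_j)$-segments with different centres, we get $\Lambda_\sigma\subseteq\Lambda_{<\sigma}$. Otherwise, let $J=\bigcup_jE(\phi_j)$. Then $\sigma_J$ is the concatenation of the $\sigma_{E(\phi_j)}$, and we get
\[
\Lambda_\sigma\subseteq\Lambda_{\sigma_J}+\Lambda_{<\sigma}\quad\text{and}\quad Y_J\subseteq\Lambda_{<\sigma}.
\]
For the second inclusion, note that the kernel of a tensor product of surjections is the sum of the submodules coming from the individual kernels. Induction on the height shows that $\Lambda_\phi=\sum_JZ_J$.

Suppose that $f=\sum f_{J'}$ with $f_{J'}\in Z_{J'}$. If $J'$ is maximal under inclusion with $f_{J'}\neq0$, then Lemma~\ref{LemRes} gives
\begin{equation}\label{eq_max}
\Res_{J'}f=\Res_{J'}f_{J'}\neq0.
\end{equation}
So the sum is direct. If $f\in\Lambda_{\sigma_J}$, then \eqref{eq_max} and Lemma~\ref{LemRes} force $J'\subseteq J$.
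\end{proof}

\subsection{Moving large blocks past runs}

Fix $G\subseteq E'$ and let $\psi_1,\dots,\psi_k$ be as in Theorem~\ref{ThmFilt}. Let $J\subseteq E$ satisfy $J\cap E'=G$. In $\sigma_J$, a run may be interrupted by large blocks. Let $\tau_J$ be the ordering that lists $\psi_1,\dots,\psi_k$ one after another, each in the order that it inherits from $\sigma_J$.

\begin{lemma}\label{LemMove}
If $J\cap E'=G$, then $\cL_{\sigma_J}=\cL_{\tau_J}$.
\end{lemma}

\begin{proof}
Distinct runs have disjoint hulls, and the segments of large blocks appear in the same order in $\sigma_J$ and $\tau_J$. So if the two orderings disagree on a pair of blocks, then one of them is a point $c$ of a run $R$, and the other is a large block $B$ whose $G$-segment $\Sigma$ has its centre in the hull of $R$.

The set $S(\Sigma)$ is symmetric about its centre and misses this hull. Hence half of its elements lie below $R$. Consecutive blocks of $\Sigma$ differ by a shift by $1$ and both miss $R$, so they have the same number of elements below $R$. Thus $B$ has equally many elements on both sides of $c$. By (I3), the operator $N(\tau_J,\sigma_J)$ is an isomorphism $\cI_{\sigma_J}\to\cI_{\tau_J}$.
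\end{proof}

\begin{lemma}\label{LemScalar}
Up to sign, the reduction of $\mu_J$ modulo $G$ is the same for all $J$ with $J\cap E'=G$.
\end{lemma}

\begin{proof}
The factors coming from two large blocks do not depend on $J$, and two points give no factor. It remains to consider the factors coming from a point and a block of a fixed $G$-segment $\Sigma$ of large blocks. Let the centres of these blocks be $y+\frac12,\dots,y+d-\frac12$ and let $\pi$ be their common representation. Modulo $G$, their variables all equal one variable $z_\Sigma$. By the functional equation, $L(s,\pi)$ and $L(s,\pi^\vee)$ have the same order $\nu$ at $s=\frac12$. We may assume that $\nu>0$.

Only points $c$ with $y\leq c\leq y+d$ and $c-y\in\Z$ can contribute. If $y<c<y+d$, then $c$ contributes $\pm(z_\Sigma-z_c)^\nu$ exactly once, whether it precedes or follows $\Sigma$. A point at $y$ contributes exactly if it follows $\Sigma$. In that case its $J$-segment has centre at least $y+d/2$, and so contains $y+d$. Likewise, a point at $y+d$ contributes exactly if it precedes $\Sigma$, and then its $J$-segment contains $y$.

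All edges between points in $[y,y+d]$ are special. So whether $y$ and $y+d$ are points of a common $J$-segment depends only on $G$. If they are not, neither contributes. If they are, exactly one contributes, and $z_y=z_{y+d}$ modulo $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmFilt}]
The first claim follows from Lemma~\ref{LemSpan}. Let $F^p$ be the sum of the submodules $\Lambda_{\sigma_J}$ with $|J\cap E'|\leq p$. By the same lemma, $F^p$ is the direct sum of the corresponding $Z_J$. Consider the map $(\Res_G)_G$ on $F^p$, where $G$ runs over the $p$-element subsets of $E'$. It kills $F^{p-1}$ by Lemma~\ref{LemRes}. Since $\Res_J$ factors through $\Res_G$ for $G\subseteq J$, equation \eqref{eq_max} shows that its kernel is exactly $F^{p-1}$. By Lemma~\ref{LemRes} again, its image is the direct sum of the modules
\[
\Gamma_G=\sum_{J\cap E'=G}\Res_G\Lambda_{\sigma_J}.
\]

By \eqref{eq_mu} and Lemmas~\ref{LemMove} and~\ref{LemScalar}, the module $\Gamma_G$ is isomorphic to the reduction of $\sum_{J\cap E'=G}u_{E\setminus J}\cL_{\tau_J}$ modulo $G$. Let $\tau^\circ$ list $\psi_1,\dots,\psi_k$ one after another, each in increasing order. Then $N(\alpha,\tau_J)=N(\alpha,\tau^\circ)N(\tau^\circ,\tau_J)$. The left factor is independent of $J$ and injective modulo $G$ by Lemma~\ref{LemRes}, so we may drop it. We may also drop the common factors $u_e$ for edges $e\notin G$ between large blocks.

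The operator $N(\tau^\circ,\tau_J)$ is induced from the corresponding operators for the $\psi_j$, and the sets $J\cap E(R)$ vary independently for different runs $R$. By (I4) and the definition of $X(R;G,C)$, what remains is $X_1\times\dots\times X_k$.
\end{proof}

\section{Cohomology of the graded pieces}\label{SecCoh}

We first reduce the cohomology of $\Gamma_G$ to that of its factors. Then we treat the two kinds of factors.

\subsection{Induced modules}

The next lemma is the computation of \cite[Theorem III.3.3]{BW}, carried out over a power series ring.

\begin{lemma}\label{LemInd}
Let $\phi=\psi_1\sqcup\dots\sqcup\psi_k$ be a standard support and let $S_j=S(\psi_j)$. Let $X_j$ be a subquotient, compatibly with the $\cO$-action, of one of the modules $\cI_\sigma$ of $\psi_j$. Let $\ell$ be the number of \emph{inversions}, that is, of pairs $a\in S_j$, $b\in S_{j'}$ with $j<j'$ and $a>b$. Then
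\[
H^{*+\ell}\bigl((X_1\times\dots\times X_k)\otimes\sgn^\eps\bigr)\cong\bigotimes_jH^*(X_j\otimes V_j\otimes\sgn^\eps),
\]
where $V_j$ is irreducible and finite-dimensional with infinitesimal character $-S_j$. If $S_j$ is an interval, then $V_j=|{\det}|^{-x_{S_j}}\sgn^{\kappa}$ with $\kappa=|\{a\in S(\phi):a<\min S_j\}|-\sum_{j'<j}|S_{j'}|$.
\end{lemma}

\begin{proof}
Let $P$ be the inducing parabolic, with Lie algebra $\mathfrak l\oplus\mathfrak n$. Shapiro's lemma and the Hochschild--Serre spectral sequence compute the left side from the relative cohomology of $\mathfrak l$ with coefficients in $H^*(\mathfrak n)\otimes\delta_P^{1/2}\otimes\sgn^\eps\otimes\widehat\bigotimes_jX_j$. By Kostant's theorem, $H^*(\mathfrak n)$ is a sum of irreducible modules with distinct infinitesimal characters, one for each shuffle.

The centre of the enveloping algebra of $\mathfrak l$ acts on $\widehat\bigotimes_jX_j$ through the local ring $\cO$. So by Wigner's lemma, only one shuffle contributes. To describe it, number the elements of $S(\phi)$ from $1$ to $n$, and let $s_1,\dots,s_n$ list $S_1,\dots,S_k$, each in increasing order. The contributing module is algebraic with highest weight $(p-s_p)_{p}$ and lies in $H^\ell(\mathfrak n)$. Its twist by $\delta_P^{1/2}$ is $\bigotimes_jV_j$. If $S_j$ is an interval, then $s_p-p=\kappa$ at the positions of $S_j$. The K\"unneth formula finishes the proof.
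\end{proof}

Let $\phi$ be standard. The components of the union of the hulls of its large blocks give clusters $C_1,\dots,C_j$. The remaining points form runs $R_0,\dots,R_j$, some of which may be empty, and from left to right we have
\begin{equation}\label{eq_decomp}
\phi=R_0\sqcup C_1\sqcup R_1\sqcup\dots\sqcup C_j\sqcup R_j.
\end{equation}

\begin{corollary}\label{CorProd}
We have $H^*(\phi,\eps)\cong H^*(R_0,\eps)\otimes H^*(C_1,\eps)\otimes\dots\otimes H^*(R_j,\eps)$, where empty runs are omitted.
\end{corollary}

\begin{proof}
No edge joins two different parts of \eqref{eq_decomp}, and each $\sigma_J$ lists the parts one after another. By the first claim of Theorem~\ref{ThmFilt}, we get $\Lambda_\phi=\Lambda_{R_0}\times\Lambda_{C_1}\times\dots\times\Lambda_{R_j}$. Apply Lemma~\ref{LemInd}, where now $\ell=0$ and $\kappa=0$.
\end{proof}

\subsection{Segments of large blocks}

\begin{lemma}\label{LemSpeh}
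Let $\Sigma$ be a segment of $d$ blocks of size $m\geq2$. Let $V$ be an irreducible finite-dimensional module with infinitesimal character $-S(\Sigma)$. Then $H^q(U_\Sigma[[z]]\otimes V)=0$ for
\[
q<1+d\left\lfloor\frac{m^2}4\right\rfloor+\binom d2\binom m2.
\]
If $d=1$ and $m=2$, the cohomology is one-dimensional and lies in degree $2$.
\end{lemma}

\begin{proof}
The identity matrix in $\mathfrak{gl}_{md}$ acts by multiplication by $mdz$. So the group in question is $H^{q-1}(\mathfrak{sl}_{md},\OO(md);U_\Sigma\otimes V)$. By \cite{Speh} and \cite[Theorem 6.16]{VZ}, the restriction of $U_\Sigma$ to $\SL_{md}(\R)$ is a sum of modules $A_{\mathfrak q}(\lambda)$. The Levi subgroup of $\mathfrak q$ in $\GL_{md}(\R)$ is $\GL_d(\CC)^{\lfloor m/2\rfloor}$, with a further factor $\GL_d(\R)$ if $m$ is odd. By \cite[Theorem 5.5]{VZ}, the cohomology of such a module vanishes in degrees below half the codimension of the symmetric space of this Levi subgroup. That number is $d\lfloor m^2/4\rfloor+\binom d2\binom m2$.

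If $d=1$ and $m=2$, then $U_\Sigma$ restricts to the sum of two discrete series of $\SL_2(\R)$. Each has one-dimensional cohomology, in degree $1$, and $\OO(2)$ exchanges them.
\end{proof}

\subsection{Runs}

Let $H_m^\eps$ be the space of invariant differential forms on $\SL_m(\R)/\mathrm{SO}(m)$ on which $\OO(m)$ acts by $\sgn^\eps$. It is an eigenspace in the cohomology of the compact dual $\mathrm{SU}(m)/\mathrm{SO}(m)$, which is classical \cite{Borel}. The space $H_m^0$ is the exterior algebra on classes $y_k$ of degree $4k+1$, where $k\geq1$ and $2k+1\leq m$. The space $H_m^1$ is zero for odd $m$. For even $m$, it is free of rank one over $H_m^0$ on the Euler class $e_m$ of degree $m$. Restriction to block diagonal matrices is given by
\begin{equation}\label{eq_restr}
y_k\longmapsto y_k\otimes1+1\otimes y_k,\qquad e_{a+b}\longmapsto e_a\otimes e_b,
\end{equation}
where classes that do not exist in the given rank are zero.

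Let $R$ be the standard run of rank $n$. We identify $E$ with $\{1,\dots,n-1\}$. A subset $J\subseteq E$ determines a composition $n=n_1+\dots+n_l$ into the sizes of the $J$-segments. Let $P_J$ be the corresponding parabolic subgroup of $\GL_n(\R)$, let $K_J=P_J\cap K$, and let $H_J^\eps=H^\eps_{n_1}\otimes\dots\otimes H^\eps_{n_l}$. Define
\[
\Omega^\eps(G,C)=\bigoplus_{G\subseteq J\subseteq E\setminus C}H_J^\eps[-l],
\]
the total complex of the cube of restriction maps. For $G=C=\emptyset$, the following proposition is a form of Franke's topological model \cite{Fr08}.

\begin{proposition}\label{PropModel}
The complex $\Omega^\eps(G,C)$ computes $H^*(X(R;G,C)\otimes\sgn^\eps)$.
\end{proposition}

\begin{proof}
\noindent\textbf{Step 1: A description of the module.}
Let $u_0$ be the variable $z_c$ of the largest point $c$, so that $\cO=\CC[[u_0,\dots,u_{n-1}]]$. The elements of $\cI_\alpha$ are the $K$-finite series $\sum_au^af_a$, where $a=(a_0,\dots,a_{n-1})$ and $f_a$ is a function on $K_\emptyset\backslash K$. Put $J(a)=\{e\in E:a_e=0\}$. Let $F_J$ consist of the series in which only multi-indices with $J(a)\subseteq J$ occur and each $f_a$ is left $K_{J(a)}$-invariant. We claim that
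\[
F_J=\sum_{J'\subseteq J}u_E\Lambda_{\sigma_{J'}}.
\]

By \eqref{eq_mu}, we have $u_E\Lambda_{\sigma_J}=u_{E\setminus J}\cL_{\sigma_J}$. For $e\in J$, we can factor $N(\alpha,\sigma_J)$ so that the two ends of $e$ are swapped last. For a segment of points, $U_\Sigma$ is a power of $|{\det}|$. So by (I4), the elements of $\cL_{\sigma_J}$ are left $K_{\{e\}}$-invariant modulo $u_e$. The groups $K_{\{e\}}$ for $e\in J(a)$ generate $K_{J(a)}$ together with $K_\emptyset$. This proves that the right side is contained in $F_J$.

Conversely, (I4) shows that the reduction of $\cL_{\sigma_J}$ modulo $J$ consists of all series of left $K_J$-invariant functions. Given $f\in F_J$, we can therefore subtract an element of $u_{E\setminus J}\cL_{\sigma_J}$ to remove all terms with $J(a)=J$. The remainder lies in $\sum_{J'\subsetneq J}F_{J'}$, and the claim follows by induction.

Consequently, $X(R;G,C)$ is the reduction of $F_{E\setminus C}$ modulo $G$. It consists of the series with $G\subseteq J(a)\subseteq E\setminus C$ and $f_a$ left $K_{J(a)}$-invariant.

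\smallskip
\noindent\textbf{Step 2: Restriction to Levi subgroups.}
Let $W_J$ be the space of differential forms on $\GL_n(\R)/K$ that transform under $P_J$ by $\sgn^\eps$. At $z=0$, the module $I_\alpha$ is the unnormalised induction of the trivial character. So evaluation at the identity identifies the cochain complex of $\cI_\alpha\otimes\sgn^\eps$ with $W_\emptyset\otimes\cO$, with differential $d+\sum_ju_j\omega_j\wedge$. Here, in terms of the diagonal Iwasawa coordinates $t_1,\dots,t_n$ and up to sign, $\omega_0=d\log(t_1\cdots t_n)$ and $\omega_e=d\log(t_1\cdots t_e)$.

A cochain takes values in left $K_J$-invariant functions exactly if the corresponding form lies in $W_J$. Hence the cochain complex of $X(R;G,C)\otimes\sgn^\eps$ is $\prod_au^aW_{J(a)}$, where $G\subseteq J(a)\subseteq E\setminus C$ and $u_e=0$ for $e\in G$.

Restricting forms to the symmetric space of the Levi subgroup of $P_J$ gives a map
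\[
W_J\longrightarrow{\textstyle\bigwedge}(\omega_0,\ \omega_e:e\notin J)\otimes H_J^\eps,
\]
where $d=0$ on the target. This map is a quasi-isomorphism, because the centre of the Levi subgroup acts with nonzero weights on the positive exterior powers of the nilradical. These maps commute with $\omega_j\wedge$ and with shrinking $J$. So they define a chain map on $\prod_au^aW_{J(a)}$, which is a quasi-isomorphism by the complete filtration by degree in $u$.

\smallskip
\noindent\textbf{Step 3: Removing the power series.}
The differential on the target is $\sum_ju_j\omega_j\wedge$ followed by restriction. By \eqref{eq_restr}, restriction maps $H_J^\eps$ to $H_{J'}^\eps$ for $J'\subseteq J$. For each $j$, give $u_j$ weight $1$ and $\omega_j$ weight $-1$. The differential preserves these $n$ weights, so the complex is the product of its weight spaces.

For $e\in E$, the weight is nonnegative, since $\omega_e$ only occurs if $a_e>0$. If it is positive, then $u_e\omega_e\wedge$ maps the terms without $\omega_e$ isomorphically to those with $\omega_e$, and the weight space is acyclic. The same holds if the weight for $j=0$ is nonnegative. The only remaining weight space is
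\[
\bigoplus_{G\subseteq J\subseteq E\setminus C}\Bigl(\omega_0\prod_{e\notin J}u_e\omega_e\Bigr)H_J^\eps,
\]
and this is $\Omega^\eps(G,C)$.
\end{proof}

\begin{corollary}\label{CorRun}
Let $R_{(n)}$ be the standard run of rank $n$.
\begin{enumerate}
\item We have $1+\sum_{n\geq1}\sum_i\dim H^{n+i}(R_{(n)},\eps)\,x^nt^i=A_\eps$. In particular, nonzero classes in $H^*(R_{(n)},\eps)$ have excess at least $-1$, and at least $n/2-2$ if $\eps=1$.
\item Nonzero classes in $H^*(X(R_{(n)};G,C)\otimes\sgn^\eps)$ have excess at least $-1-|C|-2|G|$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Lemma~\ref{LemSpan}, we have $X(R;\emptyset,\emptyset)\cong\Lambda_R$. The dual of $\Omega^\eps(\emptyset,\emptyset)$ is the rank-$n$ part of the reduced bar complex of the algebra $\cR=\CC\oplus\bigoplus_{m\geq1}(H_m^\eps)^*$. We compute $\Tor^{\cR}(\CC,\CC)$ by a standard change of rings.

Let $\xi$ have rank $1$ and degree $0$ if $\eps=0$, and rank $2$ and degree $2$ if $\eps=1$. Let $\eta_k$ have rank $0$ and degree $4k+1$. By \eqref{eq_restr}, $\cR$ is the subalgebra of $\CC[\xi]\otimes\bigwedge(\eta_1,\eta_2,\dots)$ spanned by the monomials that have rank at least $2k+1$ whenever they contain $\eta_k$. Its augmentation ideal $\fm$ satisfies $\fm^2\subseteq\xi\fm$. Hence $\cR/\xi\cR=\CC\oplus T$ with $T^2=0$, and $\fm/\xi\fm=\CC\xi\oplus T$ is a trivial module. Here
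\[
T=\bigoplus_{k\geq1}\xi^{r_k}\eta_k\cdot{\textstyle\bigwedge}(\eta_1,\dots,\eta_{k-1}),
\]
with $r_k=2k+1$ if $\eps=0$ and $r_k=k+1$ if $\eps=1$. Since $\xi$ is a central nonzerodivisor on $\cR$ and on $\fm$, we obtain
\[
\Tor^{\cR}_{p+1}(\CC,\CC)\cong\Tor_p^{\cR}(\fm,\CC)\cong\Tor_p^{\cR/\xi\cR}(\fm/\xi\fm,\CC)\cong(\CC\xi\oplus T)\otimes T^{\otimes p}.
\]
A tensor factor of rank $m$ and degree $q$ contributes $x^mt^{q+1-m}$. Summing over $p$ gives $A_\eps$. The bounds on the excess can be read off from $A_\eps$, using that $4k+2\geq\frac32(2k+2)$ for $k\geq 1$.

For (2), the complex $\Omega^\eps(\emptyset,C)$ is a tensor product of $|C|+1$ complexes as in (1). This proves the claim for $G=\emptyset$. For $e\notin G\cup C$, there is an exact sequence
\[
0\longrightarrow\Omega^\eps(G,C\cup\{e\})\longrightarrow\Omega^\eps(G,C)\longrightarrow\Omega^\eps(G\cup\{e\},C)\longrightarrow0.
\]
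The general case follows by induction on $|G|$.
\end{proof}

\begin{remark}
The space $T$ is dual to the space of forms of compact type studied in \cite{BCGP} for $\eps=0$, and is closely related to the Pfaffian forms of \cite{BHP} for $\eps=1$.
\end{remark}

\section{Proof of Theorem~\ref{ThmCluster}}\label{SecCluster}

Let $\phi$ be a standard cluster of rank $n$. By Theorem~\ref{ThmCL}, large blocks have width at least $11$, so $n\geq12$. Suppose that $H^*(\phi,\eps)$ has a nonzero class of excess $\delta$. By Theorem~\ref{ThmFilt}, so does $H^*(\Gamma_G\otimes\sgn^\eps)$ for some $G\subseteq E'$. We fix such a $G$.

\subsection*{Step 1: Distributing the degree among the large blocks}

Let $n_0$ be the number of points of $\phi$. For a large block $B$ and a point $c$, let $\kappa_B(c)$ be the smaller of the numbers of elements of $B$ below and above $c$. We say that a run $R$ is \emph{attached} to $B$ if $\min R-1\in B$. Every run of a cluster is attached to exactly one large block. We use the following notation.
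\begin{itemize}
\item $p_B$ is the number of points in the hull of $B$.
\item $h_B$ is the sum of $\kappa_B(c)-1$ over the points in the hull of $B$.
\item $r_B$ is the number of runs attached to $B$.
\item $g_B$ is $1$ if $B$ has the largest centre in its $G$-segment, and $0$ otherwise.
\item $s_B$ is $1$ if $x_B\pm\frac12$ are both points and $L(\frac12,\pi_B)=0$, and $0$ otherwise.
\end{itemize}
All sums over $B$ below run over the large blocks. Put
\[
\gamma_B=\left\lfloor\frac{m_B^2}4\right\rfloor-3m_B+\frac{w_B+1}2,\qquad \beta_B=\gamma_B+g_B+h_B-r_B-2s_B.
\]
We claim that
\begin{equation}\label{eq_main}
\delta\ \geq\ \frac n2+\sum_B\beta_B+\frac12\Bigl(\sum_Bp_B-n_0\Bigr).
\end{equation}

By Lemma~\ref{LemInd}, the degree $2n+\delta$ is the number of inversions plus one degree for each factor of $\Gamma_G$. There are at most $\sum s_B$ special edges. So by Corollary~\ref{CorRun}, the runs contribute at least $2n_0-\sum(r_B+2s_B)$. By Lemma~\ref{LemSpeh}, the other factors contribute at least $\sum(g_B+\lfloor m_B^2/4\rfloor)$, plus $\binom m2$ for each pair of blocks of size $m$ in a common $G$-segment. The number of inversions between $B$ and the points is at least $\sum_c\kappa_B(c)=p_B+h_B$.

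For distinct large blocks $B$ and $B'$, let $o(B,B')$ be the number of elements of $B'$ in the hull of $B$. Suppose that they lie in different $G$-segments and that $B$ comes first. Each element of $B'$ in the hull of $B$ forms an inversion with $\max B$. Each element of $B$ in the hull of $B'$ forms an inversion with $\min B'$. So the pair contributes at least $\frac12(o(B,B')+o(B',B))$. The same bound holds for blocks of size $m$ in a common $G$-segment, as both numbers are then at most $m-1\leq\binom m2$.

Since $\sum_{B'\neq B}o(B,B')=w_B+1-m_B-p_B$, we conclude that
\[
2n+\delta\ \geq\ 2n_0+\sum_B\left(g_B+\left\lfloor\frac{m_B^2}4\right\rfloor+\frac{w_B+1-m_B+p_B}2+h_B-r_B-2s_B\right).
\]
Subtracting $\frac52n=\frac52(n_0+\sum m_B)$ gives \eqref{eq_main}.

\subsection*{Step 2: The linear bound}

Every point lies in the hull of a large block, so the last term of \eqref{eq_main} is nonnegative. To prove part (1), it suffices to show that $\beta_B\geq0$ for all $B$, and that $\beta_B\geq1$ for the block $B_{\max}$ containing $\max S(\phi)$. Note that if $r_B>0$ or $B=B_{\max}$, then $B+1$ is not a block, and hence $g_B=1$.

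\smallskip
\noindent\textbf{Case 1: $m_B=2$.}
Here $\gamma_B=(w_B-9)/2$. If $w_B=11$, then $s_B=0$ by \eqref{eq_central}. Otherwise $w_B\geq15$. In both cases, $\gamma_B-2s_B\geq1$. We also have $r_B-g_B\leq1$, and $r_B-g_B\leq0$ if $B=B_{\max}$. The claim follows.

\smallskip
\noindent\textbf{Case 2: $m=m_B\geq3$.}
The number $\lfloor m^2/4\rfloor-3m$ is $-7$ for $m=3$, is $-8$ for $m=4$, and is always at least $-9$. By Theorem~\ref{ThmCL}, it follows that $\gamma_B\geq3$ unless $\pi_B=\Delta_{19,7}$, in which case $\gamma_B=2$.

If $s_B=1$, then $m$ is even. The run $R^*$ through $x_B\pm\frac12$ then has $\kappa_B=m/2\geq2$, so it contributes at least $|R^*|\geq2$ to $h_B$. Thus $h_B\geq2s_B$, which settles the case $g_B=0$.

Assume that $g_B=1$ and write $B=\{b_1<\dots<b_m\}$. A run starting at $b_j+1$ with $2\leq j\leq m-2$ has $\kappa_B\geq2$, so it contributes at least its size to $h_B$. At most three other runs are attached to $B$. Therefore
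\[
r_B+2s_B-h_B\leq3,
\]
except possibly if $s_B=1$ and $R^*$ has size $2$ and is attached to $B$. In that exceptional case, the left side is at most $4$ and the two middle elements of $B$ differ by $3$. Then $\pi_B\neq\Delta_{19,7}$, so $\gamma_B\geq3$. In all cases, $\beta_B\geq0$. If $B=B_{\max}$, no run starts at $b_m+1$, so the bound improves by $1$. This proves part (1).

\subsection*{Step 3: The cluster of rank $12$}

If $n=12$, Theorem~\ref{ThmCL} shows that $\phi$ consists of the block $B=\{\pm\frac{11}2\}$ with $\pi_B=\Delta_{11}$ and a run $R$ of ten points. By \eqref{eq_central}, the set $E'$ is empty. So Theorem~\ref{ThmFilt} gives $\Lambda_\phi\cong U_B[[z]]\times\Lambda_R$. In Lemma~\ref{LemInd}, we have $\ell=10$, and $\kappa=-1$ for the run. With Lemma~\ref{LemSpeh}, we get
\[
H^{q+12}(\phi,\eps)\cong H^q(R,1-\eps).
\]
Part (2) now follows from Corollary~\ref{CorRun}.

\subsection*{Step 4: Clusters of larger rank}

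If $n\geq19$, part (3) follows from part (1), as $\delta$ is an integer. Let $13\leq n\leq18$. Then every large block has size $2$ and width $11$, $15$ or $17$.

Suppose that there is only one large block $B$. Then $w_B=n-1\in\{15,17\}$ and $g_B=r_B=1$, so \eqref{eq_main} reads $\delta\geq w_B-4-2s_B$. By \eqref{eq_central}, we have $s_B=0$ if $w_B=15$. Hence $\delta\geq11$.

Suppose that there are at least two large blocks, and number $S(\phi)$ from $1$ to $n$. Every large block has one element that is at most $n-11$ and one that is at least $12$. So the $22-n$ elements $n-10,\dots,11$ are points that lie in the hull of every large block. Thus $\sum p_B-n_0\geq22-n$. By \eqref{eq_main} and Step 2, we get $\delta\geq\frac n2+1+\frac{22-n}2=12$. \qed

\section{Proof of Theorem~\ref{ThmA}, Theorem~\ref{ThmB} and Theorem~\ref{ThmC}}\label{SecMain}

By Proposition~\ref{PropDual}, the number $b_\eps(n,i)$ counts classes of excess $i-n$ over all standard supports of rank $n$. By Corollary~\ref{CorProd}, the excess is additive over the decomposition \eqref{eq_decomp}.

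\begin{proof}[Proof of Theorem~\ref{ThmA}]
First consider the supports all of whose clusters have rank $12$. They correspond bijectively to the sequences of sizes of $R_0,\dots,R_j$. By Corollary~\ref{CorRun} and Theorem~\ref{ThmCluster}, their total contribution to $1+\sum b_\eps(n,i)x^nt^i$ is
\[
\sum_{j\geq0}A_\eps^{j+1}\bigl(x^{12}t^{10}a_{1-\eps}\bigr)^j=\Phi_\eps.
\]
This proves the lower bound.

Every other support has rank at least $13$. Suppose that it has $j$ clusters. One of them contributes excess at least $11$, the others contribute at least $7$ each, and each of $R_0,\dots,R_j$ contributes at least $-1$. The total is at least $11+7(j-1)-(j+1)\geq9$. So these supports do not contribute if $i\leq n+8$ or $n\leq12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmC}]
Since $n$ is even, the group has dimension $b_1(n,i)$ by \eqref{eq_b}. Take $\eps=1$. A cluster of rank $m$ contributes excess at least
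\[
\frac m2+1\geq\frac{3m+13}7,
\]
with equality only if $m=12$. A run of rank $1$ has no cohomology. A run of rank $m\geq2$ contributes at least
\[
\frac m2-2\geq\frac{3m-13}7,
\]
with equality only if $m=2$. An empty run contributes $0>-\frac{13}7$. There is one more run than cluster in \eqref{eq_decomp}, so summing gives $i-n\geq(3n-13)/7$. This is the claimed range.

Equality forces all clusters to have rank $12$ and all of $R_0,\dots,R_j$ to have rank $2$. For $n=14j+2$, there is exactly one such support. It contributes $t^{j+1}(t^{10}a_0)^j$. The lowest term of $a_0$ is $2t^9$, so the lowest term of this polynomial is $2^jt^{20j+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmB}]
The group has dimension $b_0(n,i)+b_1(n,i)$. We first show that $b_1(n,i)=0$ in all the listed cases. If $n$ is odd, this follows from Theorem~\ref{ThmA}, since $\Phi_1$ contains only even powers of $x$. If $n=4$, it follows because the coefficient of $x^4$ in $\Phi_1$ is $t^6$. For even $n$, Theorem~\ref{ThmC} gives vanishing for $i-n<(3n-13)/7$. This bound exceeds $0$ for $n\geq6$, exceeds $3$ for $n\geq12$, and exceeds $7$ for $n\geq22$.

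The lowest term of $a_1$ is $t^{13}$, so every monomial $x^nt^i$ of $\Phi_0-A_0$ has $i-n\geq9$. By Theorem~\ref{ThmA}, the number $b_0(n,i)$ is therefore the coefficient of $x^nt^i$ in $A_0$ for $i\leq n+8$. The exponents that occur in a product of the polynomials $\lambda_k$ are $0$, $5$, or at least $9$. So the monomials of $A_0$ with $i-n\leq8$ have $i-n\in\{-1,0,4,5,8\}$. The terms with $i-n\in\{-1,0\}$ are obtained by replacing every $\lambda_k$ by $1$. This gives $(1+x)\sum_md_mx^mt^m$, and the theorem follows.
\end{proof}

\begin{remark}
The range $i\leq n+8$ in Theorem~\ref{ThmA} cannot be enlarged without changing $\Phi_1$. By \eqref{eq_central}, Step 3 of Section~\ref{SecCluster} also applies to the cluster of rank $16$ whose only large block carries $\Delta_{15}$. For $\eps=1$, it gives classes of excess $11$. Placing a run of rank $2$ on either side gives classes with $n=20$ and $i=n+9$ that $\Phi_1$ does not count.
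\end{remark}

\begin{remark}
We record two checks that play no role in the proofs. The coefficient of $x^6$ in $\Phi_0+\Phi_1$ is $t^5+t^6+t^7+2t^{10}+t^{15}$, and the coefficient of $x^7$ is $t^6+t^7+t^{12}+t^{16}+t^{21}$. Both agree with the computer calculations of Elbaz-Vincent--Gangl--Soul\'e \cite{EGS}. Moreover, the Euler characteristic of $H^*(\GL_{12}(\Z);{\det}^\eps)$ is zero by Horozov \cite{Horozov}. At $t=-1$, the coefficient of $x^{12}$ in $A_\eps$ is $1$, and the classes coming from $\Delta$ contribute $a_{1-\eps}(-1)=-1$, as required.
\end{remark}

\end{document}
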